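\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dimH}{\dim_{\rm H}}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf #1.}\ }
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]
\numberwithin{equation}{section}
\title[The dimension of the spectrum of the Harper operator]
{The Hausdorff dimension of the spectrum of the Harper operator
for all irrational frequencies}
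\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We consider the Harper (critical almost Mathieu) operator with an
arbitrary irrational frequency $\alpha$. We determine the Hausdorff
dimension of its spectrum, up to an absolute constant factor, in terms of
the continued fraction of $\alpha$. The dimension is positive if and only
if the denominators of the convergents of $\alpha$ grow at most
exponentially. For $\alpha=[n,n,\dots]$ it is asymptotic to
$2\log\log n/\log n$ as $n\to\infty$. The proofs combine an exact
renormalization of the Harper equation with quasiclassical estimates near
coalescing turning points and inside a barrier.
\end{abstract}
\maketitle

\section{Introduction, Preliminaries, and Main Results}

\subsection{The problem}
Let $\alpha\in(0,1)$ be irrational. The Harper operator acts in
$\ell^2(\Z)$ by the formula
\[
 (H\psi)(n)=\psi(n+1)+\psi(n-1)+2\cos\bigl(2\pi(x+n\alpha)\bigr)\psi(n).
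\]
It models an electron in a planar crystal in a magnetic field with flux
$\alpha$. Its spectrum $\Sigma_\alpha$ does not depend on $x\in\R$ and is
a Cantor set of Lebesgue measure zero \cite{La,AK}. We ask how the
Hausdorff dimension of $\Sigma_\alpha$ depends on $\alpha$.

The eigenvalue equation is the restriction to an arithmetic progression of
the difference equation
\begin{equation}\label{eq:harper}
 \psi(z+h)+\psi(z-h)+2\cos(2\pi z)\psi(z)=E\psi(z),\qquad h=\alpha .
\end{equation}
This equation is the principal motivation for the complex WKB method for
difference equations \cite{BF95,FK}. The reason is that, on its $k$-th
scale, $\Sigma_\alpha$ is governed by a similar equation whose step is the
$k$-th remainder of the continued fraction of $\alpha$. So each large
partial quotient produces a quasiclassical problem. The quasiclassical
descriptions of $\Sigma_\alpha$ available so far require all the partial
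quotients, from some point on, to be large. Here we obtain estimates that
hold on every scale for every $\alpha$.

\subsection{Basic facts}
\subsubsection{Continued fractions}
We put $\alpha_0=\alpha$, $a_{k+1}=\lfloor1/\alpha_k\rfloor$,
$\alpha_{k+1}=1/\alpha_k-a_{k+1}$, and $\beta_{-1}=1$,
$\beta_k=\alpha_0\cdots\alpha_k$. Let $p_k/q_k$ be the convergents of
$\alpha=[a_1,a_2,\dots]$, with $q_{-1}=0$, $q_0=1$. Then
$\beta_k=|q_k\alpha-p_k|$, $\beta_{k+1}\le\beta_{k-1}/2$, and
\begin{equation}\label{eq:cf}
 q_k\beta_{k-1}+q_{k-1}\beta_k=1,\qquad \tfrac12\le q_k\beta_{k-1}\le1,
 \qquad q_k\ge a_1\cdots a_k .
\end{equation}
Modulo $1$, any $q_k$ consecutive multiples of $\alpha$ are
$\beta_{k-1}$-separated and leave no gap longer than $2\beta_{k-1}$.

\subsubsection{The density of states and the Lyapunov exponent}
Let $N(E)$ be the integrated density of states and $L(E)$ the Lyapunov
exponent of $H$. The function $N$ is continuous, the support of $dN$ is
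$\Sigma_\alpha\subset[-4,4]$, and one has the Thouless formula
$L(E)=\int\log|E-E'|\,dN(E')$, see \cite{DF}. The function $L$ is
continuous and vanishes on $\Sigma_\alpha$ \cite{BJ}.

\subsection{Notations}
The letters $C$ and $c$ stand for positive absolute constants that may
change from line to line. In particular, they do not depend on $\alpha$,
$k$, $E$ or $h$. The same is true of the constants implied by $O(\cdot)$
and $\asymp$. We write $z=x+iy$, $X=e^{2\pi iz}$, $Y=e^{2\pi iz/h}$ and
$f^*(z)=\overline{f(\bar z)}$. A function is \emph{real} if $f^*=f$.

\subsection{Main results}
\subsubsection{The dimension}
For $0<\delta\le1$ we set
\[
 \mathcal H_k(\delta)=\sum_{i=1}^k\log\bigl(1+\min(a_i,1/\delta)\bigr).
\]
Let $\delta(\alpha)$ be the supremum of those $\delta\in(0,1]$ for which
$\mathcal H_k(\delta)\ge\delta\log q_k$ for all sufficiently large $k$.
If there are none, we put $\delta(\alpha)=0$. Our main result is
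\begin{Th}\label{th:main}
For every irrational $\alpha$,
\[
 c\,\delta(\alpha)\le\dimH\Sigma_\alpha\le C\,\delta(\alpha).
\]
\end{Th}
Let $\ell(\alpha)=\limsup_{k\to\infty}k^{-1}\log q_k$. Since
$k\log2\le\mathcal H_k(\delta)\le k\log(1+1/\delta)$, we get
\begin{Cor}\label{cor}
One has $\dimH\Sigma_\alpha>0$ if and only if $\ell(\alpha)<\infty$. In
this case $\dimH\Sigma_\alpha\ge c/\ell(\alpha)$.
\end{Cor}
Thus the vanishing of the dimension is not a Liouville phenomenon. For
instance, $e-2=[1,2,1,1,4,1,1,6,\dots]$ has irrationality exponent $2$,
and yet $\dimH\Sigma_{e-2}=0$. For large $\ell(\alpha)$ we also find the
exact constant in the upper bound.
\begin{Th}\label{th:sharp}
Uniformly in $\alpha$ with $\ell=\ell(\alpha)<\infty$,
\[
 \dimH\Sigma_\alpha\le(2+o(1))\,\frac{\log\ell}{\ell},\qquad\ell\to\infty .
\]
If $n\le a_k\le n^2$ for all $k$, then this is an asymptotic equality as
$n\to\infty$. In particular,
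\[
 \dimH\Sigma_{[n,n,\dots]}\sim\frac{2\log\log n}{\log n}.
\]
\end{Th}
We do not compute the constants in Theorem~\ref{th:main}. So it does not
give the exact dimension for an individual frequency such as the golden
mean.

\subsubsection{The Lyapunov exponent in the gaps}
Both theorems follow from a description of $L$ as a function of $N$. Let
$K$ be a large absolute constant. For $\theta\in[0,1]$ we put
\[
 \T_k=[0,1]\cap\{m\alpha+n:\ m,n\in\Z,\ |m|\le Kq_k\},\qquad
 d_k(\theta)=\dist\Bigl(\theta,\frac{\Z+1/2}{q_k}\Bigr).
\]
The points of $(\Z+1/2)/q_k$ are called the \emph{centers} of level $k$.
\begin{Th}\label{th:gaps}
There are absolute constants $K$ and $h_0>0$ such that the following holds
for all irrational $\alpha$, all $k\ge0$ and all real $E$.
\begin{enumerate}
\item If $N(E)\notin\T_k$, then $L(E)\le C\beta_{k-1}$.
\item If $N(E)\notin\T_k$ and $\alpha_k\le h_0$, then, with
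$D=d_k(N(E))$,
\[
 L(E)\le C\Bigl(\beta_k+\frac{D}{\log(1/(q_kD))}\Bigr).
\]
\item Let $\alpha_k\le h_0$ and $D\ge C\beta_k\log^2(1/\alpha_k)$. If
$J\subset[0,1]$ is a closed interval of length $2\beta_k$ on which
$d_k\ge D$, then there is $E$ such that
\[
 N(E)\in J,\qquad L(E)\ge\frac{c\,D}{\log(1/\alpha_k)} .
\]
\end{enumerate}
\end{Th}

Let us outline the proofs. In section~\ref{s:mon} we renormalize
\eqref{eq:harper} exactly, for every real $E$ and without any smallness
assumption. All the renormalized equations belong to one explicit family
with two parameters $\Delta$ and $r$, and $r=0$ is the Harper equation
itself. The two essential points are that one can always achieve
$|r|\le1$, and that the integers relating the rotation numbers on
consecutive scales are bounded a priori.

In section~\ref{s:gaps} we study this family for a small step $h$. If
$\Delta$ is small, the turning points coalesce in pairs and the Lyapunov
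exponent is small. Otherwise there is a barrier, and the next value of $r$
is exponentially small. This gives Theorem~\ref{th:gaps}.

In sections~\ref{s:main} and~\ref{s:geom} we use the conformal map with
boundary values $N+iL/\pi$. It turns Theorem~\ref{th:gaps} into estimates
of lengths in $\Sigma_\alpha$. Thanks to this, we never need to estimate
the derivatives of the renormalized equations with respect to $E$.

\subsection{Related results}
It was long believed that $\dimH\Sigma_\alpha=1/2$ for typical $\alpha$.
Wilkinson and Austin \cite{WA} questioned this and argued heuristically
that the dimension tends to zero for $\alpha=[n,n,\dots]$, $n\to\infty$.
Jitomirskaya and Krasovsky \cite{JK} proved that $\dimH\Sigma_\alpha\le1/2$
for all irrational $\alpha$.

Last and Shamis \cite{LS} found a dense $G_\delta$ set of frequencies with
dimension zero. Avila, Last, Shamis and Zhou \cite{ALSZ} extended this to
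all $\alpha$ with $\limsup q_k^{-1}\log q_{k+1}>0$.

The first frequencies with positive dimension are due to Helffer, Liu, Qu
and Zhou \cite{HLQZ1}, who later showed that the dimension can be positive
and arbitrarily small \cite{HLQZ2}. These works rest on the analysis of
Helffer and Sj\"ostrand \cite{HS} and concern eventually large partial
quotients. Recently Qu and Wang \cite{QW} obtained a lower bound for almost
every frequency. As $\ell(\alpha)<\infty$ almost surely,
Corollary~\ref{cor} overlaps with their result, and we do not claim the
almost sure positivity as new. We know of no earlier criterion for
positivity, and of no matching upper and lower bounds valid for all
$\alpha$.

The renormalization we use is the monodromization of Buslaev and Fedotov
\cite{BF01,Fe}. The minimal entire solutions, the two-parameter family of
monodromy matrices, and the idea that tunneling brings these matrices back
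to the Harper equation come from their work. A related renormalization of
cocycles is used in \cite{AK}. The solution of difference equations on
vertical strips by integrals with trigonometric kernels follows
\cite{BF95,FK}. The conformal map is that of Marchenko and Ostrovskii
\cite{MO}.

\section{Monodromy matrices}\label{s:mon}

\subsection{Cocycles}
Let $h$ be irrational, and let $M:\R\to SL(2,\R)$ be continuous,
$1$-periodic and homotopic to a constant. We put
$M^{(n)}(x)=M(x+(n-1)h)\cdots M(x)$, and extend this to $n\le0$ by the
cocycle property. The Lyapunov exponent is
\[
 L(h,M)=\lim_{n\to\infty}n^{-1}\max_x\log\|M^{(n)}(x)\|,
\]
see \cite{Fu}.

We measure angles in units of $\pi$, so that the real projective line is
$\R/\Z$. A lift $\tilde g$ of $g\in SL(2,\R)$ acts on $\R$, and
$\rot\tilde g$ denotes its translation number. One has
$|\tilde g(\varphi)-\varphi-\rot\tilde g|<1$ for all $\varphi$, and $\rot$
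is additive up to an error at most $1$. For a periodic lift $\tilde M$ of
$M$, the limit
\[
 \nu(h,\tilde M)=\lim_{n\to\infty} n^{-1}\rot\tilde M^{(n)}(x)
\]
exists, does not depend on $x$, and is continuous in $\tilde M$ \cite{He}.
Its class modulo $1$ is denoted by $\nu(h,M)$. For the transfer matrix of
\eqref{eq:harper} one has \cite{DF}
\begin{equation}\label{eq:A}
 A_E=\begin{pmatrix}E-2\cos2\pi z&-1\\1&0\end{pmatrix},\quad
 L(\alpha,A_E)=L(E),\quad \nu(\alpha,A_E)\equiv-N(E).
\end{equation}

\subsection{The family $\F$}
Let $\F$ be the set of real matrix functions
$M(z)=M_{-1}X^{-1}+M_0+M_1X$ that are homotopic to a constant in
$SL(2,\R)$ and satisfy $\det M\equiv1$ and $|\tr M_1|=1$. Clearly,
$A_E\in\F$.
\begin{Le}\label{le:nf}
By a real translation of $z$ and a constant conjugation in $SL(2,\R)$,
each $M\in\F$ is brought to the \emph{normal form}
\begin{equation}\label{eq:nf}
 \begin{pmatrix}t/2+\chi&-\kappa+r\sin2\pi z\\
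 \kappa+r\sin2\pi z&t/2-\chi\end{pmatrix},\qquad
 \begin{aligned}t&=\Delta+2\cos2\pi z,\\
 \chi&=\rho\cos2\pi z+\Delta/(2\rho).\end{aligned}
\end{equation}
Here $\Delta,r,\kappa$ are real, $\rho=\sqrt{1+r^2}$, and
\begin{equation}\label{eq:kappa}
 \kappa^2-r^2=1-\frac{\Delta^2r^2}{4\rho^2},\qquad 1+r^2=\tr(M_1M_{-1}).
\end{equation}
\end{Le}
\begin{proof}
After a translation, $\tr M=t$. We write the traceless part of $M$ as
$K_0+K_c\cos2\pi z+K_s\sin2\pi z$. On traceless real matrices, $\det$ is a
quadratic form of signature $(+,-,-)$. Let $\langle\cdot,\cdot\rangle$ be
its polarization, and let $\sigma=\det K_s$. The identity $\det M\equiv1$
means that $K_s$ is orthogonal to $K_0$ and $K_c$, and that
\[
 \det K_c=\sigma-1,\qquad \det K_0=1-\sigma-\Delta^2/4,\qquad
 \langle K_0,K_c\rangle=-\Delta/2 .
\]
If $\sigma>0$, then $K_0$ and $K_c$ lie in a negative definite plane. The
Cauchy--Schwarz inequality gives $(1-\sigma)^2+\sigma\Delta^2/4\le0$. So
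$\sigma=1$, $\Delta=0$ and $K_0=K_c=0$. Then $M$ is conjugate to the
rotation by $\pm2\pi z$ and is not homotopic to a constant. Hence
$\sigma=-r^2$ with $r$ real.

We conjugate $K_c$ to $\diag(\rho,-\rho)$. Then $K_s$ and
$K_0'=K_0-\frac{\Delta}{2\rho}\diag(1,-1)$ are orthogonal off-diagonal
matrices. If $r\ne0$, a diagonal conjugation makes $K_s$ symmetric, and
then $K_0'$ is antisymmetric. If $r=0$, then $\det K_0'=1$; we make $K_0'$
antisymmetric and find $K_s=0$. This gives \eqref{eq:nf}, and
\eqref{eq:kappa} follows by computation.
\end{proof}
In the normal form, $M_{\pm1}$ are projectors of rank one, and the range
of $M_1$ is spanned by $(1+\rho,-ir)$. The matrix $-M(z+1/2)$ is again in
normal form, with $\Delta$ replaced by $-\Delta$.
\begin{Le}\label{le:big}
There is $C_0$ such that, if $|r|\le1$ and $|\Delta|\ge C_0$, then
$\nu(h,M)\equiv0$ and $L(h,M)\ge\max(1,\log|\Delta|-C)$.
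\end{Le}
\begin{proof}
As $\kappa^2\ge0$, one has $|\Delta r|\le4$. So the upper left entry of
\eqref{eq:nf} has modulus at least $|\Delta|/2-C$, and the other entries
are $O(1)$. A fixed cone around $(1,0)$ is thus invariant, and its vectors
are expanded by at least $c|\Delta|$.
\end{proof}
We denote by $\B$ the compact set of all real translates of the normal
forms with $|r|\le1$ and $|\Delta|\le C_0$.
\begin{Le}\label{le:flip}
Let $M\in\F$ and $r\ne0$. There is a real matrix
$B^\circ=B_+X^{1/2}+B_-X^{-1/2}$, conjugate to the rotation by $\pm\pi z$,
such that $\ker B_\pm$ is the range of $M_{\pm1}$, and
\[
 \hat M(z)=B^\circ(z+h)M(z)B^\circ(z)^{-1}\in\F,\qquad
 r(\hat M)^2=r(M)^{-2}.
\]
\end{Le}
\begin{proof}
The range of $M_1$ is spanned by a vector $v$ that is not proportional to
$\bar v$. In the basis $(v,\bar v)$,
\[
 M=\begin{pmatrix}a&b\\b^*&a^*\end{pmatrix},\qquad
 a=a^0+a^1X,\quad b=b^0+b^1X,\quad|a^1|=1 .
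\]
The identity $aa^*-bb^*=1$ gives $|a^0|^2=|b^0|^2+|b^1|^2$ and
$|a^0|=|b^0||b^1|$. Hence $(|b^0|^2-1)(|b^1|^2-1)=1$. In this basis we put
$B^\circ=\diag(X^{-1/2},X^{1/2})$. Then $a$ and $b$ are replaced by
$e^{-\pi ih}a$ and $e^{-\pi ih}(b^1+b^0X^{-1})$. So $\hat M\in\F$. Finally,
$\tr(M_1M_{-1})=|b^1|^2$ and $\tr(\hat M_1\hat M_{-1})=|b^0|^2$.
\end{proof}

\subsection{Frames}
Let $M\in\F$, let $h\in(0,1)$ be irrational, and let $h'$ be the
fractional part of $1/h$. A \emph{frame} for $M$ is a real entire matrix
$\Psi$ with $\det\Psi\equiv1$, of exponential type in every vertical strip,
such that
\[
 \Psi(z+h)=\pm M(z)\Psi(z)\qquad\text{and}\qquad
 M'(z):=\Psi(hz+1)^{-1}\Psi(hz)\in\F .
\]
We call $M'$ the \emph{monodromy matrix}. The frame is \emph{stable} if
all $\hat M\in\F$ close to $M$ have frames such that $\hat M'\to M'$ as
$\hat M\to M$.

Let $\tilde\Psi$ be a continuous lift of $\Psi$ over $\R$. There is
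$j\in\Z$ such that $\tilde\Psi(x+h)$ is $\tilde M(x)\tilde\Psi(x)$ followed
by the translation by $j$. It follows that the lift
$\tilde M'(x)=\tilde\Psi(hx+1)^{-1}\tilde\Psi(hx)$ is $1$-periodic. So the
homotopy condition on $M'$ is automatic. Next,
\[
 \Psi(x+nh)=\pm M^{(n)}(x)\Psi(x),\qquad
 \Psi(hx+n)^{-1}=M'^{(n)}(x)\Psi(hx)^{-1}.
\]
We compute from each of these formulas the linear growth rates of
$\max_{0\le s\le1}\log\|\Psi(x+s)\|$ and of $\rot\tilde\Psi(x)$ as
$x\to+\infty$. This gives
\begin{equation}\label{eq:rel}
 L(h,M)=hL(h',M'),\qquad \nu(h,\tilde M)+j=-h\,\nu(h',\tilde M').
\end{equation}
\begin{Pro}\label{pro:frame}
Every $M\in\B$ has a stable frame for which $M'$ is a translate of a normal
form with $|r|\le1$. Moreover, if $\nu,\nu'\in[-1,1]$ represent $\nu(h,M)$
and $\nu(h',M')$, then
\begin{equation}\label{eq:labels}
 \nu=-h\nu'+j_1+j_2h,\qquad j_1,j_2\in\Z,\quad|j_1|\le C,\quad|j_2|\le C/h .
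\end{equation}
\end{Pro}
\begin{proof}
After a translation, $\tr M_1=1$. Steps 1--3 apply to any such $M\in\F$.

\step1 We construct solutions near $i\infty$. At $X=0$ the polynomial $XM$
equals the rank one projector $M_{-1}$. So, for small $|X|$, the matrix $M$
strongly contracts a neighborhood of the range of $M_{-1}$ in the complex
projective line. Similarly, $M^{-1}$ contracts a neighborhood of the kernel
of $M_{-1}$. By the contraction principle, there are $\Theta(X)\in SL(2,\C)$
and $f(X)=\sum_{n\ge1}f_nX^n$, holomorphic in a disk around $0$, such that
\begin{equation}\label{eq:Theta}
 M(z)\Theta(X)=\Theta(e^{2\pi ih}X)\diag\bigl(X^{-1}e^{f},Xe^{-f}\bigr).
\end{equation}
The columns of $\Theta(0)$ span the range and the kernel of $M_{-1}$. The
disk and the bounds on $\Theta$ and $f$ are independent of $h$ and locally
uniform in $M$. Both functions depend continuously on $M$.

Let $m_n$ be the integer nearest to $nh$. We put
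\[
 g(z)=\sum_{m_n=0}\frac{f_nX^n}{e^{2\pi inh}-1}
 +\sum_{m_n\ge1}f_n\,\frac{X^n-Y^{m_n}}{e^{2\pi inh}-1}.
\]
One has $|e^{2\pi inh}-1|\ge4|nh-m_n|$. If $m_n\ge1$, then $m_n/h\ge2n/3$,
and so
\[
 |X^n-Y^{m_n}|\le2\pi|z|\,h^{-1}|nh-m_n|\,e^{-4\pi ny/3},\qquad y>0 .
\]
Hence there is $y_0\ge1$ such that $|g(z)|\le C|z|e^{-y}/h$ for $y\ge y_0$.
Clearly $g(z+h)-g(z)=f(X)$. With $\gamma(z)=e^{-\pi iz(z-h)/h}$, the matrix
\[
 \Psi_+(z)=\Theta(X)\diag\bigl(\gamma e^g,\gamma^{-1}e^{-g}\bigr),
 \qquad y\ge y_0,
\]
solves $\Psi_+(z+h)=M(z)\Psi_+(z)$. Furthermore,
\begin{equation}\label{eq:mu}
 \Psi_+(z+1)=\Psi_+(z)\diag(\mu,\mu^{-1}),\qquad\mu=\mu_0Y^{-1}(1+O(Y)),
 \quad|\mu_0|=1 .
\end{equation}
Here $\mu$ is $h$-periodic, and $O(Y)$ refers to $Y\to0$ for fixed $h$.

\step2 Let $a,b\in\frac12\Z$ and $a-b\in\Z$. Let $V_{a,b}$ be the space of
entire vector functions $\psi$ such that
$\psi(z+h)=(-1)^{2a}M(z)\psi(z)$, and both $\Psi_+^{-1}\psi$ and
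$\Psi_+^{-1}\psi^*$ are of the form $(O(Y^a),O(Y^b))$ as $y\to+\infty$.

This is the space of sections of a holomorphic vector bundle
$\mathcal E_{a,b}$ of rank $2$ on the Riemann sphere of the variable $Y$.
Over $\C\setminus\{0\}$, the bundle is the quotient of $\C\times\C^2$ by
$(z,v)\mapsto(z+h,(-1)^{2a}M(z)v)$. At $0$ and $\infty$ it is trivialized
by $\Psi_+\diag(Y^a,Y^b)$ and its conjugate. Its degree is $-2(a+b)$, and
$\mathcal E_{a+1/2,b+1/2}=\mathcal E_{a,b}\otimes\mathcal O(-1)$. By the
Birkhoff--Grothendieck theorem, $\mathcal E_{a,-a}$ is isomorphic to
$\mathcal O(n)\oplus\mathcal O(-n)$ for some $n\ge0$. So it is trivial if
and only if $V_{1/2+a,1/2-a}=0$.

We claim that $\mathcal E_{0,0}$ or $\mathcal E_{1/2,-1/2}$ is trivial.
Otherwise there are nonzero real $\psi\in V_{1/2,1/2}$ and
$\phi\in V_{1,0}$. By \eqref{eq:mu}, $\psi(\cdot-1)\in V_{3/2,-1/2}$. The
determinants $\det(\psi,\phi)$ and $\det(\psi(\cdot-1),\phi)$ are entire,
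$h$-antiperiodic, and tend to $0$ as $y\to\pm\infty$. So they vanish, and
$\psi(z+1)=\eta(z)\psi(z)$ with $\eta$ real, meromorphic and $h$-periodic.
The vector $\psi$ has finitely many zeros modulo $h$. Therefore $\eta$ has
equally many zeros and poles in $0<|Y|<\infty$. But \eqref{eq:mu} shows
that $\eta$ has order $\pm1$ at $Y=0$. Being real, it has the same order at
$Y=\infty$. This is impossible for a rational function.

\step3 Let $\mathcal E_{a,-a}$ be trivial, $a\in\{0,1/2\}$. A real basis of
$V_{a,-a}$ gives a real entire matrix $\Psi$ with $\det\Psi\equiv1$ and
\begin{equation}\label{eq:Z}
 \Psi=\Psi_+\diag(Y^a,Y^{-a})\,Z(Y),
\end{equation}
where $Z$ is holomorphic and invertible in $|Y|\le e^{-2\pi y_0/h}$. By
\eqref{eq:mu}, the $h$-periodic matrix $\Psi(z)^{-1}\Psi(z+1)$ has a simple
pole at $Y=0$. Its residue is a unimodular multiple of the projector
\begin{equation}\label{eq:Pi}
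 \Pi_+=Z(0)^{-1}\diag(1,0)\,Z(0).
\end{equation}
As this matrix is real, it is a trigonometric polynomial of degree one in
$z/h$. So $\Psi$ is a frame, and
\begin{equation}\label{eq:r}
 1+r(M')^2=\tr(\Pi_+\overline{\Pi_+}).
\end{equation}
This frame is stable. Indeed, for a fixed finite cover of the sphere, the
transition matrices of $\mathcal E_{a,-a}$ depend continuously on $M$. A
small perturbation of the trivial bundle on the sphere is trivial, and the
trivialization with a prescribed value at one point depends continuously
on the perturbation.

If $|r(M')|>1$, we apply Lemma~\ref{le:flip} to $(h',M')$ and replace
$\Psi(z)$ by $\Psi(z)B^\circ(z/h)^{-1}$. Then we multiply $\Psi$ on the
right by a constant matrix to bring $M'$ to a translate of a normal form.
Both operations preserve stability.

\step4 It remains to prove \eqref{eq:labels} for $M\in\B$. Let $\psi$ be
the first column of \eqref{eq:Z}. Let $m$ be the maximum of the norm of the
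first column of $Z$ on the line $y=y_0$. It is attained at a point $z_0$
with $0\le\re z_0\le h$. By the formula for $\Psi_+$, one has
$|\psi(z_0)|\ge me^{-C/h}$, and
\[
 |\psi(z)|\le me^{C(1+|x|)/h}\qquad\text{for}\quad y_0\le|y|\le10y_0 .
\]
In the strip $|y|\le y_0$, the difference equation shows that $\psi$ grows
at most exponentially in $x$. So the maximum principle applies to
$\psi(z)e^{-z^2/h}$ there. Altogether, $|\psi|\le me^{C/h}$ for
$|z|\le10y_0$.

By Jensen's formula, one of the two components of $\psi$ has at most $C/h$
zeros in $[0,1]$. Hence $\rot\tilde\Psi(x)-\rot\tilde\Psi(0)=O(1/h)$ for
$0\le x\le1$. The operations at the end of step 3 preserve this estimate.

Take the lift $\tilde M$ with rotation number $\nu$, and let
$n=\lfloor1/h\rfloor$. As $\B$ is compact, $\rot\tilde M^{(n)}(0)=O(n)$.
Comparing $\tilde\Psi(nh)$ with $\tilde\Psi(0)$, we get $nj=O(1/h)$. So
$j=O(1)$, and \eqref{eq:labels} follows from \eqref{eq:rel}.
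\end{proof}

\subsection{Uniqueness}
We call $M,\hat M\in\F$ \emph{equivalent} for the step $h$ if
\[
 \hat M(z)=\pm B(z+h)M(z)B(z)^{-1},
\]
where $B$ is a real Laurent polynomial in $X^{1/2}$ with $\det B\equiv1$
and $B(z+1)=\pm B(z)$.
\begin{Le}\label{le:unique}
Let $M$ and $\hat M$ be equivalent.
\begin{enumerate}
\item Their monodromy matrices, for any frames, are equivalent for the
step $h'$.
\item If $|r(M)|<1$ and $|r(\hat M)|<1$, then $\hat M$ is obtained from
$\pm M$ by a real translation and a constant conjugation in $SL(2,\R)$.
\end{enumerate}
\end{Le}
\begin{proof}
The matrix $\hat\Psi^{-1}B\Psi$ is real, entire, $h$-periodic up to sign,
and of exponential type in vertical strips. So it is a Laurent polynomial
in $Y^{1/2}$. It conjugates $M'$ to $\pm\hat M'$. This proves (1).

To prove (2), let $\Theta$ and $\hat\Theta$ be as in \eqref{eq:Theta}. The
matrix $\hat\Theta^{-1}B\Theta$ is meromorphic in $X^{1/2}$ at $0$ and
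intertwines the two diagonal cocycles. Comparing orders at $X=0$, we see
that it is diagonal. Let $n\in\frac12\Z$ be the order of its first entry.
Replacing $B(z)$ by $B(z)M^{(j)}(z-jh)$ and $M(z)$ by $M(z-jh)$ changes
$n$ by $-j$. So we may assume that $n\in\{0,1/2\}$.

If $n=0$, then $B$ is bounded, hence constant. If $n=1/2$, then
$B=B_+X^{1/2}+B_-X^{-1/2}$, and $\ker B_\pm$ is the range of $M_{\pm1}$.
These two lines are distinct since $\det B\ne0$. So $r(M)\ne0$. With
$B^\circ$ from Lemma~\ref{le:flip}, the matrix $B(B^\circ)^{-1}$ is
bounded, hence constant. Then $|r(M)r(\hat M)|=1$, which is excluded.
\end{proof}

\section{The Lyapunov exponent in the gaps: the proof of
Theorem~\ref{th:gaps}}\label{s:gaps}

\subsection{The proof of Theorem~\ref{th:gaps} up to two propositions}
The quasiclassical input consists of two statements. In both of them
$M\in\B$ and $h\le h_0$, where $h_0$ is sufficiently small.
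\begin{Pro}\label{pro:turn}
Let $d=\dist(\nu(h,M),\Z+1/2)$. Then
\[
 L(h,M)\le C\Bigl(h+\frac d{\log(1/d)}\Bigr),\qquad
 d\le C(|\Delta|+h)\log(1/h).
\]
\end{Pro}
\begin{Pro}\label{pro:barrier}
There is an absolute constant $C_1$ such that, if
$|\Delta|\ge C_1h\log(1/h)$, then $M$ has a stable frame with
$|r(M')|\le e^{-c|\Delta|/h}$.
\end{Pro}
Let us derive Theorem~\ref{th:gaps} from them.

\step1 Fix $E\in\R$ and put $M_{(0)}=A_E$. As long as $M_{(i)}\in\B$, we
apply Proposition~\ref{pro:frame} with $h=\alpha_i$ and put
$M_{(i+1)}=M_{(i)}'$. If $|\Delta(M_{(i)})|>C_0$, the process stops. Let
$\nu_i\in[-1,1]$ represent $\nu(\alpha_i,M_{(i)})$. We multiply
\eqref{eq:labels} by $(-1)^i\beta_{i-1}$ and sum over $i<k$. Recall that
$\beta_i\equiv\pm q_i\alpha$ modulo $1$, that $q_i/\alpha_i\le2q_{i+1}$,
and that $q_1+\dots+q_k\le Cq_k$. Using also \eqref{eq:A} and
\eqref{eq:rel}, we find that, whenever $M_{(k)}$ is defined,
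\begin{equation}\label{eq:iter}
 \begin{gathered}
 L(E)=\beta_{k-1}L(\alpha_k,M_{(k)}),\\
 -N(E)\equiv(-1)^k\beta_{k-1}\nu_k+m\alpha\pmod1,\qquad|m|\le Cq_k .
 \end{gathered}
\end{equation}
If the process stops at a level $i\le k$, then Lemma~\ref{le:big} gives
$L(E)\ge\beta_{k-1}$ and, for $K$ large enough, $N(E)\in\T_k$. Otherwise
$M_{(k)}\in\B$, and $L(E)\le C\beta_{k-1}$. This proves (1).

\step2 Let $M_{(k)}\in\B$ and $h=\alpha_k\le h_0$. We multiply the
congruence in \eqref{eq:iter} by $q_k$ and use \eqref{eq:cf}. This gives
$q_kN(E)\equiv\pm\nu_k+O(h)$, and so
\begin{equation}\label{eq:d}
 \dist(\nu_k,\Z+1/2)=q_kd_k(N(E))+O(h).
\end{equation}
Now (2) follows from Proposition~\ref{pro:turn}.

\step3 Let us prove (3). Put $\Lambda=D/(\beta_k\log(1/h))$, so that
$\Lambda\ge C\log(1/h)$. Assume that $L<c_1\beta_k\Lambda$ on the interval
$I=N^{-1}(J)$, where $c_1$ is small. Then $L<\beta_{k-1}$ on $I$, and
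$M_{(k)}\in\B$ for all $E\in I$. By \eqref{eq:d} and
Proposition~\ref{pro:turn}, $|\Delta(M_{(k)})|\ge ch\Lambda$.

We define $M_{(k+1)}$ by means of Proposition~\ref{pro:barrier}. Its
parameters satisfy $|r|\le e^{-c\Lambda}$. By Lemma~\ref{le:big} and
\eqref{eq:rel}, they also satisfy $|\Delta|\le Ce^{c_1\Lambda}$. So, for
small $c_1$,
\begin{equation}\label{eq:near}
 |r|<1,\qquad|\Delta r|<1 .
\end{equation}

Let $M\in\F$ satisfy \eqref{eq:near}. By \eqref{eq:kappa},
$|\kappa|>|r|$. So, in the normal form, no $M(x)$ fixes the line spanned by
$(1,0)$. This line is defined invariantly as the eigenline of the larger
eigenvalue of $\re(M_1/\tr M_1)$. Let $\varphi\in\R$ be a lift of it. There
is a unique lift $\tilde M$ with $\varphi<\tilde M(x)\varphi<\varphi+1$ for
all $x$. We denote its rotation number, for the step $\alpha_{k+1}$, by
$\nu_*(M)$. Then $0\le\nu_*(M)\le1$, and $\nu_*$ is continuous. It is not
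changed by translations, constant conjugations in $SL(2,\R)$, or a change
of sign.

By Lemma~\ref{le:unique}, the number $\nu_*(E)=\nu_*(M_{(k+1)})$ is the
same for all chains of $k+1$ frames that start from $A_E$ and end with a
matrix satisfying \eqref{eq:near}. Our frames are stable, and
\eqref{eq:near} is an open condition. So $\nu_*(E)$ is continuous on $I$.
By \eqref{eq:rel}, the continuous function
$N(E)+(-1)^{k+1}\beta_k\nu_*(E)$ takes its values in the countable set
$\Z+\alpha\Z$. It is therefore constant on $I$. Hence $J=N(I)$ has length
at most $\beta_k$, a contradiction. \qed

\subsection{The proof of Proposition~\ref{pro:turn}}
We may take $M$ in normal form. For real $x$, let
$\varrho(x)=\pi^{-1}\arccos(t(x)/2)$ if $|t|\le2$. We put $\varrho=0$ if
$t\ge2$, and $\varrho=1$ if $t\le-2$. The function
$\bar\varrho(\Delta)=\int_0^1\varrho\,dx$ is nonincreasing, and
$\bar\varrho(0)=1/2$. Differentiating under the integral sign, one finds
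\begin{equation}\label{eq:dos}
 |\bar\varrho(\Delta)-1/2|\asymp|\Delta|\log(1/|\Delta|),\qquad
 |\Delta|\le1/2 .
\end{equation}
Below, $\Delta_0$ is a small absolute constant, and $h_0$ is chosen after
it.

\step1 Let $|\Delta|\ge\Delta_0$. We may assume that $\Delta>0$. Then
$t>-2$, and there is a lift with $|\rot\tilde M(x)|=\varrho(x)$. For fixed
$n$, one has $M^{(n)}(x)-M(x)^n\to0$ as $h\to0$, uniformly on $\B$. So, for
$h$ small depending on $n$,
\[
 |\nu(h,\tilde M)|\le\bar\varrho(\Delta_0)+C/n .
\]
Taking $n$ large, we get $d\ge c$. Both estimates are then trivial.

\step2 From now on, $|\Delta|\le\Delta_0$ and
$\omega=\sqrt{|\Delta|+h}$. Conjugating by $\diag(1,-1)$ changes only the
signs of $\kappa$, $r$ and $\nu$. So we may assume that $\kappa>0$. By
\eqref{eq:kappa}, the entry $M_{21}$ is at least $c$ on $\R$. Let
$e_1=(1,0)$, and let $P(x)=M_{21}^{-1/2}\,(Me_1,\,-e_1)$. This matrix is
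analytic, bounded and homotopic to a constant, and
\[
 P^{-1}MP=A(t):=\begin{pmatrix}t&-1\\1&0\end{pmatrix}.
\]

Let $\sigma(x)=\dist(x,\frac12\Z)$, and let $C_2$ be a large constant. All
the real turning points, where $t=\pm2$, lie in the \emph{inner zones}
$\sigma\le C_2\omega$. There $t=\pm2+O(\omega^2)$, and we use the basis
\[
 U=\omega^{-1/2}P\begin{pmatrix}\pm1&-\omega\\1&0\end{pmatrix}.
\]
As $h\le\omega^2$, one has $U(x+h)^{-1}M(x)U(x)=\pm(I+O(\omega))$. An orbit
crosses an inner zone in $O(\omega/h)$ steps. So the crossing contributes
$O(\omega^2/h)$ to the logarithm of the norm. Its contribution to the
rotation is $\sum\varrho+O(\omega^2/h)$, the sum being taken over the
orbit.

\step3 In the \emph{outer zones} $\sigma\ge C_2\omega$, one has
$t=2\cos\vartheta$ with $\vartheta=\pi\varrho$ and
$\sin\vartheta\asymp\sigma$. We use the basis
\[
 U=(\sin\vartheta)^{-1/2}P
 \begin{pmatrix}\cos\vartheta&-\sin\vartheta\\1&0\end{pmatrix}.
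\]
Then $U^{-1}MU$ is the rotation by $\vartheta$. In a complex
$c\sigma$-neighborhood of $x$, one has $U^{-1}U'=O(1/\sigma)$. So one step
is the rotation by $\vartheta$ followed by
$U(x+h)^{-1}U(x)=I+O(h/\sigma)$. Hence an outer zone contributes
$\sum\varrho+O(\log(1/h))$ to the rotation.

To estimate the norm, we let the matrices act on the unit disk with the
hyperbolic metric. For $|\zeta|\le1/2$, one step is the map
\[
 \zeta\mapsto e^{2i\vartheta}\zeta+b(x)+O(|\zeta|h/\sigma),\qquad
 b=O(h/\sigma),\quad b'=O(h/\sigma^2).
\]
Put $\zeta(x)=b(x)/(1-e^{2i\vartheta(x)})$. Then $\zeta=O(h/\sigma^2)$, so
that $|\zeta|\le1/2$ for large $C_2$. Also $\zeta'=O(h/\sigma^3)$. One step
therefore maps $\zeta(x)$ to $\zeta(x+h)+O(h^2/\sigma^3)$. The steps are
isometries, and along the orbit
$\sum h^2/\sigma^3\le Ch/\omega^2\le C$. So the product over an outer zone
is bounded.

\step4 At the common boundary of two zones, the two bases differ by a
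bounded matrix. All the bases are $P$ times a matrix with second row
$(c',0)$, $c'>0$, so they produce no additional winding. Adding up over one
period, we get
\[
 L(h,M)\le C(|\Delta|+h),\qquad
 \nu(h,M)\equiv\bar\varrho(\Delta)+O\bigl(|\Delta|+h\log(1/h)\bigr).
\]
With \eqref{eq:dos}, this proves the second estimate of the proposition. If
$|\Delta|\ge Ch$ and $\Delta_0$ is small, it also gives
$d\ge c|\Delta|\log(1/|\Delta|)$. Then $|\Delta|\le Cd/\log(1/d)$, and the
first estimate follows. \qed

\subsection{The proof of Proposition~\ref{pro:barrier}}
We may assume that $M$ is in normal form and that $\Delta>0$. Put
$\omega=c_2\sqrt\Delta$ with $c_2$ small. Then
$\omega^2\ge c_2^2C_1h\log(1/h)$, where $C_1$ is chosen large after $c_2$.
We work in the vertical strip $|x|\le3\omega$, which passes through the
middle of the barrier $t>2$. We show that $\mathcal E_{0,0}$ is, up to an
exponentially small error, a sum of two trivial line bundles.

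\step1 In this strip, $\re t-2\ge\Delta/2+\cosh2\pi y-1$. So the eigenvalue
$\lambda=t/2+\sqrt{t^2/4-1}$ of $M$ is holomorphic, is positive on $i\R$,
and satisfies
\[
 \log|\lambda|\ge c(\omega+|y|),\qquad\lambda'/\lambda=O(1).
\]
Put $p=\lambda-M_{22}=\sqrt{t^2/4-1}+\chi$. Then $\re p\ge ce^{2\pi|y|}$.
The columns of
\[
 F_0=\begin{pmatrix}1&-M_{12}/p\\M_{21}/p&1\end{pmatrix}
\]
are eigenvectors of $M$ for $\lambda$ and $\lambda^{-1}$. Both $F_0$ and
$F_0'$ are bounded, and $\det F_0=(\lambda-\lambda^{-1})/p$ has modulus at
least $c\omega$. So, with $F=(\det F_0)^{-1/2}F_0$,
\begin{equation}\label{eq:F}
 F(z+h)^{-1}M(z)F(z)=\bigl(I+O(h/\omega)\bigr)\diag(\lambda,\lambda^{-1}).
\end{equation}

\step2 Note that $h/\omega$ is much smaller than $\omega$. So, acting on
the lines spanned by $(1,u)$, the matrix \eqref{eq:F} maps the disk
$|u|\le1/2$ into itself and contracts it by the factor $|\lambda|^{-1}$.
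Its inverse acts in the same way on the lines spanned by $(v,1)$.

Let $n=\lfloor\omega/h\rfloor$ and $|x|\le\omega$. Let $u(z)$ be the image
of $u=0$ after $n$ steps from $z-nh$. Let $v(z)$ be the image of $v=0$
after $n$ backward steps from $z+nh$. These functions are holomorphic, and
$u',v'=O(1/\omega)$ for $|x|\le\omega/2$. By the contraction, they are
invariant up to the error
\[
 \varepsilon(y)=\exp\bigl(-c\,\omega(\omega+|y|)/h\bigr).
\]
Below, we decrease the constant $c$ in $\varepsilon$ a few times to absorb
factors $O(h^{-C}e^{C|y|/\omega})$. This is possible because $C_1$ is
large. With $G=(1-uv)^{-1/2}F\begin{pmatrix}1&v\\u&1\end{pmatrix}$, we get
\[
 G(z+h)^{-1}M(z)G(z)=\diag(\lambda_1,\lambda_1^{-1})\bigl(I+O(\varepsilon)\bigr),
 \qquad\lambda_1=\lambda\,\bigl(1+O(h/\omega)\bigr).
\]

\step3 Let $\phi(z)=\int_0^z\log\lambda_1(\zeta-h/2)\,d\zeta$, and let
\[
 g_1(z)=\frac{\pi}{2h}\int_\R\frac{\phi(z+ihs)}{\cosh^2\pi s}\,ds .
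\]
By the residue theorem, $g_1(z+h)-g_1(z)=\log\lambda_1(z)$. On $i\R$, the
integrand in $\phi$ has imaginary part $O(h/\omega)$. Everywhere it is
$O(1+|y|)$. Therefore
\[
 |\re g_1(z)|\le C(1+|y|/\omega),\qquad|x|\le2h .
\]

\step4 Let $\psi\in V_{0,0}$. For $|x|\le2h$, we put
$w=\diag(e^{-g_1},e^{g_1})G^{-1}\psi$. On this strip, $\psi$ grows at most
like $e^{C|y|}$, by the formula for $\Psi_+$. So $w$ grows at most like
$e^{C|y|/\omega}$, and
\begin{equation}\label{eq:w}
 w(z+h)=\bigl(I+O(\varepsilon)\bigr)w(z).
\end{equation}
The function $\xi(z)=w(z+h/2)-w(z-h/2)$ thus decays exponentially as
$|y|\to\infty$. For $|x|\le3h/2$, let
\[
 (S\xi)(z)=\frac1{2ih}\int_{z+i\R}\tan\frac{\pi(z-\zeta)}h\;\xi(\zeta)\,d\zeta .
\]
By the residue theorem, $(S\xi)(z+h/2)-(S\xi)(z-h/2)=\xi(z)$. So $w-S\xi$
is $h$-periodic. It grows more slowly than $e^{2\pi|y|/h}$, and hence is a
constant $w_0$. The tangent is bounded by $1$ on the line of integration.
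So $w$ is bounded and has limits as $y\to\pm\infty$. By \eqref{eq:w},
\begin{equation}\label{eq:w0}
 \sup|w-w_0|\le\varepsilon(0)\,|w_0| .
\end{equation}

\step5 By \eqref{eq:w0}, a nonzero section of $\mathcal E_{0,0}$ has no
zeros in $0<|Y|<\infty$. So $\mathcal E_{0,0}$ is trivial. Let $\Psi$ be
the stable frame \eqref{eq:Z} with $a=0$. Let $W_\pm$ be the limits of
$\diag(e^{-g_1},e^{g_1})G^{-1}\Psi$ as $y\to\pm\infty$. By \eqref{eq:w0},
$W_+W_-^{-1}=I+O(\varepsilon(0))$.

For large $y$, the columns of $\Theta$ define exactly invariant line fields
lying in the two disks of step 2. So these fields differ from $u$ and $v$
by $O(\varepsilon)$. Hence the off-diagonal entries of
$\diag(e^{-g_1},e^{g_1})G^{-1}\Psi_+$ tend to $0$ as $y\to+\infty$. This
means that $W_+Z(0)^{-1}$ is diagonal. So, in \eqref{eq:Pi},
$\Pi_+=W_+^{-1}\diag(1,0)W_+$. The same argument in the lower half-plane
gives $\overline{\Pi_+}=W_-^{-1}\diag(1,0)W_-$. Now \eqref{eq:r} yields
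$r(M')^2=O(\varepsilon(0))$, which proves the proposition. \qed

\section{Proof of the main theorems}\label{s:main}

\subsection{Two geometric lemmas}
By the remark following \eqref{eq:cf}, an interval of length $\beta_{k-1}$
contains at most $C$ points of $\T_k$. The components of
$[0,1]\setminus\T_k$ have length at most $2\beta_{k-1}$. We put
$n_i(\theta)=\lfloor d_i(\theta)/\beta_i\rfloor$, so that
$0\le n_i\le a_{i+1}$. Let
\[
 G_i(n)=\begin{cases}n/\log(1/\alpha_i)&\text{if $\alpha_i\le h_0$ and
 $n\ge C_3\log^2(1/\alpha_i)$,}\\0&\text{otherwise,}\end{cases}
\]
where $C_3$ is a large absolute constant.
\begin{Le}\label{le:up}
Let $J$ be a component of $[0,1]\setminus\T_k$, and let $\theta\in J$. The
length of the interval $N^{-1}(J)$ satisfies
\[
 |N^{-1}(J)|\le C\min\Bigl(\beta_{k-1},\
 \exp\Bigl(-c\sum_{i<k}G_i(n_i(\theta))\Bigr)\Bigr).
\]
\end{Le}
\begin{Le}\label{le:low}
There are absolute constants $R$ and $h_1>0$, and indices
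$k_0<k_1<\dots$ with $k_{j+1}-k_j\le C$, that have the following
properties.

Among the numbers $\alpha_i$ with $k_j\le i<k_{j+1}$, only the last one can
be at most $h_1$. If it is not, we put $m_j=2$ and $s_j=C$. If it is, then
$a=a_{k_{j+1}}\ge16R$; we choose any integer $m_j\in[2,a/(8R)]$ and put
\[
 s_j=(1+\epsilon)\log a+\frac{Cm_j}{\log(a/m_j)}+C\log m_j+C_\epsilon .
\]
Here $\epsilon\in(0,1]$ is arbitrary, and $C_\epsilon$ depends only on
$\epsilon$. Then
\[
 \dimH\Sigma_\alpha\ge\liminf_{j\to\infty}
 \frac{\log m_0+\dots+\log m_{j-1}}{s_0+\dots+s_j}.
\]
\end{Le}
These lemmas are proved in section~\ref{s:geom}.

\subsection{The upper bounds}
The closures of the intervals $N^{-1}(J)$ cover
$\Sigma_\alpha=\operatorname{supp}dN$. Choose a point $\theta_J$ in each
$J$. Inside an interval of length $\beta_{i-1}$, the set where $n_i$ has a
given value is covered by $C$ intervals of length $\beta_i$. By induction,
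at most $C^{k+1}$ components $J$ have given values of
$n_0(\theta_J),\dots,n_{k-1}(\theta_J)$.

Let $0<\epsilon<1$ and $s>0$. We take the geometric mean of the two bounds
in Lemma~\ref{le:up} with the weights $1-\epsilon$ and $\epsilon$, and sum
over the values of the $n_i$. With $b_i=\log(1+a_i)$, this gives
\begin{equation}\label{eq:cover}
 \sum_J|N^{-1}(J)|^s\le C^{1+s}\,q_k^{-(1-\epsilon)s}
 \prod_{i=1}^kC\min\Bigl(a_i,\ b_i^2+\frac{b_i}{\epsilon s}\Bigr).
\end{equation}
If the right-hand side tends to $0$ along a subsequence of $k$, then
$\dimH\Sigma_\alpha\le s$.

Let us prove the upper bound in Theorem~\ref{th:main}. It is trivial if
$\delta(\alpha)=1$. Otherwise take $\delta\in(\delta(\alpha),1]$. Then
$\mathcal H_k(\delta)<\delta\log q_k$ for infinitely many $k$. Let
$\epsilon=1/2$ and $s\ge\delta$. We have
$\log(b_i^2/\delta)\le3\log(1/\delta)+2\delta b_i$. So the logarithm of the
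$i$-th factor in \eqref{eq:cover} is at most
\[
 C\log\bigl(1+\min(a_i,1/\delta)\bigr)+2\delta b_i .
\]
Also $b_1+\dots+b_k\le C\log q_k$ for $k\ge2$. Hence, for these $k$, the
product is at most $q_k^{C\delta}$. It suffices to take $s=C'\delta$ with
$C'$ large, and to let $\delta\downarrow\delta(\alpha)$.

For Theorem~\ref{th:sharp}, we take $k$ along a sequence on which
$k^{-1}\log q_k\to\ell$. For large $k$, the mean of the $b_i$ is at most
$\ell+1$. The function $b\mapsto\log(b^2+b/(\epsilon s))$ is increasing and
concave. So, for $s\ge1/\ell$ and $\ell\ge1$, the product in
\eqref{eq:cover} is at most $(C\ell^2/\epsilon)^k$. We can therefore take
any such $s$ with
\[
 (1-\epsilon)s\ell>2\log\ell+\log(C/\epsilon).
\]
As $\epsilon$ is arbitrary, this proves the upper bound in
Theorem~\ref{th:sharp}.

\subsection{The lower bounds}
Let $0<\delta<\delta(\alpha)$. Then $\mathcal H_k(\delta)\ge\delta\log q_k$
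for all large $k$. In Lemma~\ref{le:low} we take $\epsilon=1$ and, whenever
there is a choice,
\[
 m_j=\max\bigl(2,\lfloor\min(a/(8R),1/\delta)\rfloor\bigr).
\]
Let $k=k_{j+1}$. Up to additive constants that depend only on $\alpha$ and
$\delta$, the numerator in Lemma~\ref{le:low} is at least
$c\mathcal H_k(\delta)$, and the denominator is at most
\[
 C\log q_k+Ck/\delta\le C\mathcal H_k(\delta)/\delta .
\]
So $\dimH\Sigma_\alpha\ge c\delta$. This completes the proof of
Theorem~\ref{th:main}.

Now let $n\le a_k\le n^2$ for all $k$. Fix $\epsilon$, and let $n$ be
large. Then all the $\alpha_i$ are at most $h_1$, and so $k_{j+1}=k_j+1$.
We take $m_j=m=\lfloor\epsilon\log^2n\rfloor$. Then
$s_j\le(1+C\epsilon)\log a_{k_{j+1}}$. By \eqref{eq:cf} and
Lemma~\ref{le:low},
\[
 \dimH\Sigma_\alpha\ge\frac{\log m}{(1+C\epsilon)\,\ell}.
\]
As $\ell\asymp\log n$, one has $\log m=(2+o(1))\log\ell$. This completes
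the proof of Theorem~\ref{th:sharp}. \qed

\section{Proof of the geometric lemmas}\label{s:geom}

\subsection{The comb}
For $\im E>0$, let
\[
 \Phi(E)=1+\frac i\pi\int\log(E-E')\,dN(E').
\]
As $\re\Phi'>0$, the function $\Phi$ is univalent. It is continuous up to
$\R$, where it equals $N+iL/\pi$, and it tends to infinity at infinity. So
it maps the upper half-plane onto a \emph{comb} $\Omega$. This is the
half-strip $\{0<\re w<1,\ \im w>0\}$ with a vertical slit $\Phi(g)$ for
each bounded gap $g$ of $\Sigma_\alpha$. Each slit starts on the real axis
and has height less than $1$.

Let $w_0=\Phi(iC)$, where $C$ is so large that $\im w_0\ge2$. For an
interval $J\subset(0,1)$, let $u_J$ be the harmonic measure in $\Omega$ of
the part of the boundary lying over $J$. By conformal invariance,
\begin{equation}\label{eq:hm}
 |N^{-1}(J)|\asymp u_J(w_0).
\end{equation}

\subsection{Proof of Lemma~\ref{le:up}}
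By Theorem~\ref{th:gaps}(1), the boundary of $\Omega$ over $J$ lies within
distance $C\beta_{k-1}$ of the real point $\theta$. Comparing $\Omega$ with
the upper half-plane, we get $u_J(w_0)\le C\beta_{k-1}$. This is the first
bound.

For $\eta\ge C\beta_{k-1}$, let $\Gamma_\eta$ be the maximal horizontal
segment in $\Omega$ that contains $J+i\eta$. A Brownian path from $w_0$
that leaves $\Omega$ over $J$ must first meet all the segments
$\Gamma_\eta$, $\eta\le1$, in the order of decreasing $\eta$.

Suppose that $\Gamma_\eta$ has length at most $l\le\eta$. Its ends lie on
two vertical parts of the boundary that go down to the real axis. So a
Brownian path starting on $\Gamma_\eta$ leaves $\Omega$ before reaching
$\Gamma_{\eta-l}$ with probability at least $c$.

Now let $i<k$, let $n=n_i(\theta)$, and assume that $G_i(n)>0$. We apply
Theorem~\ref{th:gaps}(3) to the two intervals of length $2\beta_i$ adjacent
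to $J$. If such an interval is not contained in $[0,1]$, we use the side of
the half-strip instead. We find that $\Gamma_\eta$ has length at most
$l=6\beta_i$ for
\[
 C\beta_i\le\eta\le c\,\beta_iG_i(n).
\]
Since $C_3$ is large, this range contains at least $c\,G_i(n)$ disjoint
intervals of length $l$. It lies in $(\beta_i,\beta_{i-1})$, so the ranges
for different $i$ are disjoint. The strong Markov property now gives
$u_J(w_0)\le\exp(-c\sum_iG_i(n_i))$. By \eqref{eq:hm}, this is the second
bound. \qed

\subsection{Proof of Lemma~\ref{le:low}}
We choose $R\ge16$ so that every interval of length $\beta_{k-1}$ contains
a closed interval of length $3\beta_{k-1}/R$ disjoint from $\T_k$. Then we
choose $h_1\le\min(h_0,1/(16R),1/(8K))$. If $\alpha_k\le h_1$, then $\T_k$
lies within $K\beta_k\le1/(8q_k)$ of $\Z/q_k$. So
Theorem~\ref{th:gaps}(2) applies wherever $d_k\le1/(4q_k)$.

\subsubsection{Boxes}
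A \emph{box} of level $k$ and aspect $A\ge1$ is a closed interval
$J\subset(0,1)$ of length $R\beta_{k-1}$ such that $L\le A\beta_{k-1}$ on
$N^{-1}(J)$. Its \emph{top} $w_J\in\Omega$ is the point at height
$A\beta_{k-1}$ over the midpoint of $J$. Comparing $u_J$ with the harmonic
measure of the base of the rectangle $J\times[0,2A\beta_{k-1}]$, we get
\begin{equation}\label{eq:top}
 u_J(w_J)\ge e^{-CA}.
\end{equation}

We say that the passage from $w$ to $w'$ \emph{costs} at most $s$ if
$u(w)\ge e^{-s}u(w')$ for every positive harmonic function $u$ in $\Omega$.
By Harnack's inequality, the passage along a path costs at most
\[
 C\int\frac{|dw|}{\dist(w,\partial\Omega)} .
\]
If $\Omega$ contains a circular sector of opening $\pi/(1+\epsilon)$, there
is a better bound. The passage along the axis of the sector, from the
distance $\eta'$ from the vertex to the distance $\eta<\eta'$, costs at
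most $(1+\epsilon)\log(\eta'/\eta)+C$. Here $\eta'$ is at most half the
radius. To see this, one maps the sector onto a half-disk.

\subsubsection{One step of the construction}
Let $J$ be a box of level $k=k_j$ and aspect $A$. Let $k'\ge k$ be the
first index such that $\beta_{k'-1}\le\beta_{k-1}/R^2$ or
$\alpha_{k'}\le h_1$. Then $k'-k\le C$ and
$\beta_{k'-1}\asymp\beta_{k-1}$. We construct $2m_j-1$ adjacent boxes in
$J$.

{\it The case $\beta_{k'-1}\le\beta_{k-1}/R^2$.} We put $k_{j+1}=k'$. The
middle half of $J$ contains three adjacent intervals of length
$R\beta_{k'-1}$ that avoid $\T_k$. By Theorem~\ref{th:gaps}(1), they are
boxes of level $k'$ and aspect $A'=C$. We pass from $w_J$ to any of their
tops by one horizontal and one vertical segment. This costs at most $CA$.

{\it The case $\beta_{k'-1}>\beta_{k-1}/R^2$.} Here $\alpha_{k'}\le h_1$.
We put $k_{j+1}=k'+1$, and write $q=q_{k'}$, $\beta=\beta_{k'}$,
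$a=a_{k'+1}$ and $m=m_j$. The middle half of $J$ contains a center
$\theta_c$ of level $k'$. We take $2m-1$ adjacent intervals of length
$R\beta$ placed symmetrically about $\theta_c$. As $2Rm\beta\le1/(4q)$,
Theorem~\ref{th:gaps}(2) shows that $L\le A'\beta$ whenever
$|N-\theta_c|\le2Rm\beta$, where
\[
 A'=C\Bigl(1+\frac m{\log(a/m)}\Bigr).
\]
So these intervals are boxes of level $k'+1$ and aspect $A'$. We pass from
$w_J$ to any of their tops in three stages.
\begin{itemize}
\item We go to $\theta_c+iC/q$. This costs at most $CA$.
\item We go down vertically to $\theta_c+iCm\beta$. By
Theorem~\ref{th:gaps}(2), on this segment the distance to $\partial\Omega$
is comparable to the height. By the same estimate, $\Omega$ contains a
sector with vertical axis, vertex $\theta_c+iC\beta$, opening
$\pi/(1+\epsilon)$ and radius $c_\epsilon/q$, where $c_\epsilon>0$ depends
only on $\epsilon$. So this stage costs at most
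$(1+\epsilon)\log a+C_\epsilon$.
\item We move horizontally until we are over the chosen box, and then go
down to its top. This costs at most $C\log m$.
\end{itemize}

\subsubsection{Completing the proof}
We start from any box of some level $k_0$. At each step, the first, third,
\dots, $(2m_j-1)$-th of the new boxes are called \emph{children}, and the
others \emph{separators}. The construction is continued inside the
children. The levels $k_j$ are the same along all branches.

Let $J$ be a separator created at the step $j$. We add up the costs of
passing from $w_0$ to $w_J$, and use \eqref{eq:top} and \eqref{eq:hm}. The
terms $CA$ are accounted for by the numbers $s_i$. We get
\[
 |N^{-1}(J)|\ge e^{-S_j},\qquad S_j=s_0+\dots+s_j+C(\alpha).
\]

Let us give each child created at the step $j$ the mass
$(m_0\cdots m_j)^{-1}$. This defines a probability measure on $(0,1)$. Let
$\mathfrak m$ be its image under the map
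$\theta\mapsto\min N^{-1}(\theta)\in\Sigma_\alpha$. Between any two
children of the step $j-1$ there is a separator of a step at most $j-1$.
So an interval $I$ with $e^{-S_j}\le|I|<e^{-S_{j-1}}$ meets the image of at
most one such child. Therefore
\[
 \mathfrak m(I)\le(m_0\cdots m_{j-1})^{-1}.
\]
The mass distribution principle now gives the lemma. \qed

\end{document}
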